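# The bosonic Laughlin gap and the yrast curve of a rapidly rotating Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study N bosons in the planar lowest Landau level with contact interaction. We prove that the interaction has a spectral gap of at least 1/16, uniformly in N. We then answer a question of Lewin and Seiringer: the Laughlin state is the exact ground state of the trapped gas above a rescaled coupling that does not depend on N. Finally we prove a local density approximation at all filling factors. It shows that the limiting yrast curve exists and has exactly one cusp, and that the density has a macroscopic plateau at filling 1/2. All computations can be checked by hand.

## 1. Introduction

The N-particle space consists of the symmetric entire functions of $z_1,\dots,z_N$ that are square integrable against $e^{-\sum|z_i|^2}$. Let $P_{ij}$ be the orthogonal projection that replaces both $z_i$ and $z_j$ by $(z_i+z_j)/2$. Put
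$$H=\sum_{i<j}P_{ij},\qquad \mathcal L=\sum_i z_i\partial_{z_i}.$$
These operators commute. In units of the coupling constant, a rapidly rotating Bose gas in a harmonic trap has Hamiltonian $H+\omega\mathcal L$ with $\omega>0$ [LS].

The *yrast energy* $I_N(L)$ is the lowest eigenvalue of $H$ on $\{\mathcal L=L\}$. The kernel of $H$ consists of the multiples of the Laughlin function $\prod_{i<j}(z_i-z_j)^2$, which has $L=N(N-1)$.

### Previous results

**Mean-field regime.** $I_N(L)$ is known exactly for $L\le N$ (see [LS]). For $L\ll N^2$, Lieb, Seiringer and Yngvason [LSY] reduced the ground state energy to Gross–Pitaevskii theory. Nguyen and Rougerie [NR] proved the local density approximation for that theory. The constant in it was recently identified with the triangular Abrikosov constant [DS].

**Quantum Hall regime.** For $L\sim N^2$, [LSY] pose the problem of finding lower bounds. Lewin and Seiringer [LS, §2.2] ask whether the left slope of the convex hull of $\ell\mapsto I_N(\ell N^2)/N$ at the Laughlin point stays away from zero. Equivalently, is the Laughlin state the ground state whenever $N\omega$ is below a fixed constant? The density bounds of [LRY] apply only inside $\ker H$. Density plateaus were predicted in [CLRS], assuming a local density approximation.

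**Gaps.** The uniform gap conjecture is recorded in [R, Appendix A]. For *fermions* at filling 1/3 it was proved in 2026 using large exact certificates [O1, SK]; see also [G]. Lower bounds on the cost of excess fermions are proved in [O2, M]. For bosons a gap is known for a truncated thin-cylinder model [WY]. I know of no earlier uniform gap for the full bosonic interaction.

### New results

**Theorem 1.** For every $N$, $H^2\ge H/16$.

**Theorem 2.** There is a universal $c>0$ such that, for all $N\ge2$ and $L\ge0$,
$$I_N(L)\ \ge\ c\,\frac{N(N-1)-L}{N}.\tag{1}$$
For $0<\omega<c/N$, the Laughlin function is the unique ground state of $H+\omega\mathcal L$. For $0<\omega\le c/(2N)$, every eigenvector with excitation energy below $1/32$ lies in $\ker H$.

This answers the question of Lewin and Seiringer. A direct use of the gap would cover only $\omega\lesssim N^{-2}$.

Throughout, **$dx$ is Lebesgue measure on $\mathbb C$ divided by $\pi$**, and $|D|=\int_Ddx$. A state on Fock space has a particle density $\rho$ and an interaction energy density $h$, defined in §2. In this normalization $\rho$ is the local filling factor. Define
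$$\mathcal P(D,\mu)=\sup_{\rm states}\int_D(\mu\rho-h)\,dx .$$

**Theorem 3.** For squares $D_s$ of side $s$, the limit $p(\mu)=\lim_{s\to\infty}\mathcal P(D_s,\mu)/|D_s|$ exists. It is convex and vanishes for $\mu\le0$. There is $\mu_c\in(0,4]$ such that
$$p(\mu)=\mu/2\quad(0\le\mu\le\mu_c),\qquad p(\mu)>\mu/2\quad(\mu>\mu_c).$$
If $V$ is continuous, polynomially bounded, and nonnegative outside a compact set, then
$$\lim_{R\to\infty}R^{-2}\inf_{\rm states}\int\big(h(x)+V(x/R)\rho(x)\big)\,dx=-\int p(-V(x))\,dx.\tag{2}$$

**Theorem 4.** Let $J(\mu)=\int_0^\mu p$.

(a) If $N\to\infty$ and $L/N^2\to\ell\in(0,\infty)$, then
$$\frac{I_N(L)}N\longrightarrow Y(\ell):=\sup_{\mu>0}\Big(\mu-2\sqrt{\ell J(\mu)}\Big).$$
The function $Y$ vanishes on $[1,\infty)$. It is strictly convex and $C^1$ on $(0,1)$, and $Y'(1^-)=-\mu_c/2<0$.

(b) Let $N\to\infty$ and $N\omega\to p(\mu)$ with $\mu>0$. The densities of any $N$-particle ground states of $H+\omega\mathcal L$ satisfy
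$$\rho(x/\sqrt\omega)\rightharpoonup p'(\mu-|x|^2)$$
against compactly supported continuous functions. The limit equals $1/2$ wherever $\mu-\mu_c<|x|^2<\mu$.

We do not optimize the constant $1/16$, compute $c$, or determine $p$ beyond $\mu_c$.

### Method

Holomorphic functions cannot be localized. The key idea of [NR] is to relax this constraint, cut and paste in a larger space, and define the local energy implicitly by a thermodynamic limit. We apply this idea to the quantum field: we cut it in $L^2$ and project it back. Smooth cutting gives Theorem 2, and cutting into squares gives Theorem 3.

Theorem 2 also needs a local form of the gap. For this we compare the normal-ordered $H^2$ with averaged squares, a strategy from [O1, SK] going back to [K]. Our squares are the Landau-level components of the cubic field $a^*aa$, together with $(n-1)(n-2)\ge0$ for integers $n$. Related cubic operators appear in [SK]. Removing a pair and then thinning its neighbourhood, as we do in §4, has a fermionic precedent in [O2]. No theorem from these papers is used.

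## 2. Notation

Identify an entire function $f$ with $fe^{-|x|^2/2}\in L^2(dx)$. The projection $\Pi$ onto such functions has kernel
$$k(x,y)=e^{x\bar y-|x|^2/2-|y|^2/2},\qquad |k(x,y)|=e^{-|x-y|^2/2}.$$
On bosonic Fock space, define $A(x)$ on $n$-particle functions by $A(x)f=\sqrt n\,f(x,\cdot)$. Set $a_x=e^{-|x|^2/2}A(x)$. Then $[a_x,a_y^*]=k(x,y)$, so $n_x=a_x^*a_x$ has spectrum $\{0,1,2,\dots\}$. With $\mathcal N$ the number operator,
$$\mathcal N=\int n_x\,dx,\qquad \mathcal L+\mathcal N=\int|x|^2n_x\,dx,\qquad H=\int a_x^{*2}a_x^2\,dx .$$

A *state* is a density matrix with $\langle\mathcal N^2\rangle<\infty$. Its densities are $\rho(x)=\langle n_x\rangle$ and $h(x)=\langle n_x(n_x-1)\rangle$. A *polynomial vector* is a finite sum of symmetric polynomials.

Since $n_x$ is integer valued,
$$\rho\le1+h/2,\qquad \mu\rho-h\le(\mu+1)^2/4.\tag{3}$$
Also $a_x^*a_y^*a_xa_y=n_xn_y-k(x,y)a_x^*a_y$. Cauchy–Schwarz and (3) therefore give, for unit vectors $\Phi$,
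$$\|a_xa_y\Phi\|^2\le h(x)+h(y)+2.\tag{4}$$

We use localization in Fock space [L]. Let $T:\mathfrak g\to\mathfrak h$ be a contraction between one-particle spaces. Lift the isometry $u\mapsto Tu\oplus(1-T^*T)^{1/2}u$ to Fock space and trace out the second factor. This turns a state with reduced density matrices $\gamma^{(j)}$ into a state with reduced density matrices $T^{\otimes j}\gamma^{(j)}T^{*\otimes j}$.

## 3. The gap

For a polynomial vector $\Psi$ put $E=\langle\Psi,H\Psi\rangle$ and
$$S=\iint\|a_x^2a_y^2\Psi\|^2\,dx\,dy,\qquad S_{\rm loc}=\iint e^{-\frac2{27}|x-y|^2}\|a_x^2a_y^2\Psi\|^2\,dx\,dy .$$

**Proposition 5.** $\ \|H\Psi\|^2\ \ge\ \frac1{16}E+S-\frac12S_{\rm loc}$.

Theorem 1 follows, since $S_{\rm loc}\le S$, polynomials are dense, and $H$ is bounded at fixed $N$.

### 3.1. Three-body terms

Use the coordinates $Z=(2x+y)/3$ and $r=y-x$, which have Jacobian one. Expand
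$$A(x)^2A(y)\Psi=\sum_m g_m(Z)r^m,$$
and put
$$T_m=m!\,(3/2)^{m+1}\int\|g_m(Z)\|^2e^{-3|Z|^2}dZ\ \ge0.$$
The expansion is finite. The $r$-derivative of $A(Z-r/3)^2A(Z+2r/3)$ vanishes at $r=0$, so **$T_1=0$**.

Since $2|x|^2+|y|^2=3|Z|^2+\frac23|r|^2$, for $\lambda>0$ we have
$$\iint e^{-\lambda|x-y|^2}\|a_ya_x^2\Psi\|^2\,dx\,dy=\sum_m(1+3\lambda/2)^{-m-1}T_m.\tag{5}$$

**Lemma 6.** Let $q_j(m)=\sum_i\binom ji\binom mi(-3)^i$. Then
$$\|H\Psi\|^2=E+2\sum_m(-\tfrac12)^mT_m+S,\tag{6}$$
$$2^jE+\sum_m(-\tfrac12)^mq_j(m)T_m\ge0\qquad(j\ge0).\tag{7}$$

*Proof.* Let $\Lambda_j(u)=\sum_i\binom ji(-u)^i/i!$ be the Laguerre polynomial. The kernel $\Pi_j(x,y)=\Lambda_j(|x-y|^2)k(x,y)$ is that of the orthogonal projection onto the $j$-th Landau level. Hence
$$0\le\iint\Pi_j(x,y)\langle a_x^*a_x^2\Psi,a_y^*a_y^2\Psi\rangle=X_j+X_j',$$
where commuting $a_x$ past $a_y^*$ gives
$$X_j=\iint\Pi_j(x,y)k(x,y)\langle a_x^2\Psi,a_y^2\Psi\rangle,\qquad X_j'=\iint\Pi_j(x,y)\langle a_ya_x^2\Psi,a_xa_y^2\Psi\rangle .$$

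The vector $k(x,y)^2a_y^2\Psi$ is $e^{-2|x-y|^2}$ times an entire function of $y$ that equals $a_x^2\Psi$ at $y=x$. By the mean value property,
$$X_j=E\int_0^\infty\Lambda_j(u)e^{-2u}du=2^{-j-1}E .$$

In $X_j'$ the total exponent is
$$x\bar y-2|x|^2-2|y|^2=-3|Z|^2-r\bar Z-\tfrac43|r|^2,$$
and $A(y)^2A(x)\Psi=\sum_n g_n(Z+r/3)(-r)^n$. Integration by parts against $e^{-3|Z|^2}$ replaces $\bar Z$ by $\frac13\partial_Z$ acting on $g_n$. Thus $e^{-r\bar Z}$ cancels the shift by $r/3$. The angular integral in $r$ then forces $n=m$, and
$$X_j'=\sum_m\frac{(-1)^mT_m}{m!\,(3/2)^{m+1}}\int_0^\infty\Lambda_j(u)u^me^{-4u/3}du
=\frac12\sum_m(-\tfrac12)^mT_m\sum_l\binom jl\binom{m+l}l(-\tfrac34)^l .$$
By $\binom{m+l}l=\sum_i\binom mi\binom li$, the inner sum equals $4^{-j}q_j(m)$. This proves (7).

Finally, $a_x^2a_y^{*2}=2k(x,y)^2+4k(x,y)a_y^*a_x+a_y^{*2}a_x^2$. So $\|H\Psi\|^2=2X_0+4X_0'+S$, which is (6). ∎

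**Lemma 7.** Let $\beta_M(m)=\binom Mm2^{M-m}3^{-M}$. There are numbers $U_M\ge0$, $M\ge0$, with $\sum_M(27/28)^{M+1}U_M=S_{\rm loc}$ and
$$\sum_m\beta_M(m)T_m\le\tfrac32(E+U_M).\tag{8}$$

*Proof.* Define vectors $\Psi_M(y)$ by the Taylor expansion
$$e^{-|y|^2-2\bar yr}A(y+r)^2\Psi=\sum_M\sqrt{2^{M+1}/M!}\;r^M\,\Psi_M(y).$$
Up to a phase, $a_{y+r}^2\Psi$ is $e^{-|r|^2}$ times this series. For $i=0,1,2$ set $U_M^{(i)}=\int\|a_y^i\Psi_M(y)\|^2dy$. With $t=2/(2+\lambda)\in(0,1)$, integration in $r$ gives
$$\iint e^{-\lambda|x-y|^2}\|a_y^ia_x^2\Psi\|^2\,dx\,dy=\sum_Mt^{M+1}U_M^{(i)} .$$

- For $i=0$ the left side is $E/\lambda=Et/(2-2t)$. Hence $U_M^{(0)}=E/2$.
- For $i=1$ it is $\sum_m(t/(3-2t))^{m+1}T_m$, by (5). Hence $U_M^{(1)}=\frac13\sum_m\beta_M(m)T_m$.
- For $i=2$ and $\lambda=2/27$ it is $S_{\rm loc}$. We take $U_M=U_M^{(2)}$.

The first inequality in (3), applied to $\Psi_M(y)$ at the point $y$, gives $U_M^{(1)}\le U_M^{(0)}+\frac12U_M^{(2)}$. This is (8). ∎

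### 3.2. An elementary inequality

Let $Q=141q_2+46q_3+9q_4+q_5$. Explicitly,
$$Q(m)=197-1383m+3087\binom m2-2484\binom m3+1134\binom m4-243\binom m5 .$$

**Lemma 8.** For every integer $m\ge0$ other than $1$,
$$(-1)^m\big(Q(m)-3392\big)\le\frac92\binom{10}m+6\Big(\frac95\Big)^m.\tag{9}$$

*Proof.* The values $Q(0),\dots,Q(14)$ are

197, −1186, 518, 2825, 4385, 4739, 4076, 2990, 2237, 2492, 4106, 6863, 9737, 10649, 6224.

The left side of (9) is therefore negative for $m=0,2,5,8,11,13$. The remaining cases with $m\le14$ are:

| $m$ | 3 | 4 | 6 | 7 | 9 | 10 | 12 | 14 |
|---|---|---|---|---|---|---|---|---|
| left side | 567 | 993 | 684 | 402 | 900 | 714 | 6345 | 2832 |
| right side, rounded down | 574 | 1007 | 1149 | 907 | 1235 | 2146 | 6940 | 22488 |

For $m=15+n$ with $n\ge0$,
$$3392-Q(m)=11844+31623n+25668\binom n2+10989\binom n3+2511\binom n4+243\binom n5 .$$
The coefficient of $\binom ni$ lies between $0$ and $40400\,(4/5)^i$, and $40400<6(9/5)^{15}$. By the binomial theorem, $0\le3392-Q(m)\le6(9/5)^m$. ∎

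### 3.3. Proof of Proposition 5

Since $141\cdot4+46\cdot8+9\cdot16+32=1108$, inequality (7) gives
$$\sum_m(-\tfrac12)^mQ(m)T_m\ge-1108E.$$
Set
$$w_M=\frac92\Big(\frac32\Big)^{10}\delta_{M,10}+\frac{60}{28}\Big(\frac{27}{28}\Big)^M.$$
The negative binomial series shows that $\sum_Mw_M\beta_M(m)$ is $2^{-m}$ times the right side of (9). Moreover,
$$\sum_Mw_M<320,\qquad \tfrac32w_M\le848\,(27/28)^{M+1}.$$
(For $M=10$, use $w_{10}<262$ and $(27/28)^{11}\ge17/28$.) Using $T_1=0$, then (9), then (8), we get
$$3392\sum_m(-\tfrac12)^mT_m\ \ge\ -1108E-\sum_Mw_M\sum_m\beta_M(m)T_m\ \ge\ -1588E-848S_{\rm loc}.$$
Divide by $1696$ and insert the result in (6). Since $1-1588/1696>1/16$, the proposition follows. ∎

## 4. The Laughlin state is the ground state

For $\omega,\mu>0$, let $G_{\omega,\mu}=H+\omega\mathcal L-\mu\mathcal N$ on Fock space, and let $E_0(\omega,\mu)$ be its ground state energy. Its energy density $h+(\omega|x|^2-\omega-\mu)\rho$ is bounded below by (3) and is nonnegative outside a disc. So $E_0$ is finite.

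Since $G_{\omega,\mu}=G_{\omega/2,\mu+1}+\frac\omega2\mathcal L+\mathcal N$, only finitely many of the finite-dimensional $(\mathcal N,\mathcal L)$ sectors meet the spectrum below any given level. Thus ground states exist. The ground space is spanned by polynomial joint eigenvectors of $H$, $\mathcal N$ and $\mathcal L$.

The next lemma is a localization estimate of IMS type. Its error per unit area is $R^{-4}$, so its total error on a region of diameter $R$ tends to zero.

**Lemma 9.** There is a universal $C_0$ with the following property. For $R\ge3$ and $z\in\mathbb C$, put
$$\eta(x)=\exp\Big(1-\sqrt{1+|x-z|^2/R^2}\Big),\qquad \varepsilon=C_0(R^{-4}+\mu+\omega).$$
Then every polynomial vector $\Phi$ satisfies
$$\langle\Phi,(G_{\omega,\mu}-E_0)\Phi\rangle\ge(1-\varepsilon)\int\eta(x)\|a_x^2\Phi\|^2dx-4\varepsilon R^2\|\Phi\|^2.\tag{10}$$

*Proof.* We have $0<\eta\le1$ and $\int\eta=4R^2$. Also
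$$|\nabla\eta|\le\eta/R,\qquad|\nabla^2\eta|\le C\eta/R^2,\qquad\eta(x+r)\le e^{|r|}\eta(x).$$
Normalize $\Phi$. Put $u(x)=a_x\Phi$, $F(x,y)=a_xa_y\Phi$ and $\chi=1-\eta$. Localize $\Phi$ with the contraction $\Pi\chi\Pi$. The new state, marked by a prime, has
$$\rho'(x)=\|\Pi(\chi u)(x)\|^2,\qquad h'(x)=\|\Pi^{\otimes2}(\chi^{\otimes2}F)(x,x)\|^2 .$$
We will use the convexity inequality
$$\|tv+w\|^2\le t\|v\|^2+\|w\|^2/(1-t)\qquad(0\le t<1).\tag{11}$$

*Interaction.* Since $k(x,X+r)k(x,X-r)=k(x,X)^2e^{-|r|^2}$,
$$\Pi^{\otimes2}(\chi^{\otimes2}F)(x,x)=\int2k(x,X)^2\,W(X)\,dX,$$
where
$$W(X)=2\int e^{-|r|^2}\chi(X+r)\chi(X-r)F(X+r,X-r)\,dr .$$
The kernel $2k^2$ is an orthogonal projection, onto the lowest Landau level for the doubled field. Hence $\int h'\le\int\|W\|^2$.

The function $e^{|r|^2}F(X+r,X-r)$ is entire in $r$, so
$$2\int e^{-|r|^2}F(X+r,X-r)\,dr=F(X,X).$$
The product $\chi(X+r)\chi(X-r)$ is even in $r$, so Taylor's formula gives
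$$|\chi(X+r)\chi(X-r)-\chi(X)^2|\le CR^{-2}|r|^2e^{|r|}\eta(X).$$
Thus $W(X)=\chi(X)^2F(X,X)+e(X)$, where, by Cauchy–Schwarz and (4),
$$\|e(X)\|^2\le CR^{-4}\eta(X)^2\int e^{-|r|^2}\big(h(X+r)+1\big)\,dr .$$
Apply (11) with $t=\chi^2$ and use $1-\chi^2\ge\eta$. This gives
$$\langle H\rangle'\le\langle H\rangle-\int\eta h+CR^{-4}\int\eta\,(h+1).$$

*Particle number.* Since $\Pi(\chi u)=u-\Pi(\eta u)$, we have $\langle\mathcal N\rangle'\ge\langle\mathcal N\rangle-2\int\eta\rho$.

*Angular momentum.* Let $b=\partial_x+\bar x/2$, with $\partial_x$ the complex derivative. Integration by parts shows that $b$ commutes with $\Pi$, and $\langle\mathcal L\rangle=\int\|bu\|^2$. By (11) with $t=\chi$,
$$\langle\mathcal L\rangle'\le\int\|\chi\,bu+(\partial_x\chi)u\|^2\le\langle\mathcal L\rangle+\int\eta\rho .$$

Combining the three estimates with $\rho\le h+1$ yields
$$E_0\le\langle G_{\omega,\mu}\rangle'\le\langle G_{\omega,\mu}\rangle-\int\eta h+\varepsilon\int\eta\,(h+1),$$
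which is (10). ∎

**Proposition 10.** There is a universal $\mu_0>0$ such that, for $\omega,\mu\in(0,\mu_0]$, every ground state of $G_{\omega,\mu}$ lies in $\ker H$. Hence
$$E_0(\omega,\mu)=\min_{n\ge0}\big(\omega n(n-1)-\mu n\big).\tag{12}$$

*Proof.* Choose $R$ large and then $\mu_0$ small, so that $\varepsilon\le\frac12$ and $2\mu+4\varepsilon R^2<\frac1{16}$.

Let $\Psi$ be a normalized ground state on which $H=E$, $\mathcal N=n$ and $\mathcal L=L$. The vector $\Phi_z=a_z^2\Psi$ has $n-2$ particles and degree at most $L$. Therefore
$$\langle\Phi_z,(G_{\omega,\mu}-E_0)\Phi_z\rangle\le\langle\Phi_z,H\Phi_z\rangle+(2\mu-E)\|\Phi_z\|^2 .$$
Apply (10) to $\Phi_z$ with $\eta$ centred at $z$, and integrate over $z$. Since $\eta(x)\ge e^{-|x-z|^2/(2R^2)}\ge e^{-2|x-z|^2/27}$, we obtain
$$S-E^2+2\mu E\ \ge\ \tfrac12S_{\rm loc}-4\varepsilon R^2E .$$
Proposition 5 says $S-E^2\le\frac12S_{\rm loc}-\frac1{16}E$. Together these give
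$$\big(\tfrac1{16}-2\mu-4\varepsilon R^2\big)E\le0,$$
so $E=0$. The least angular momentum in the $n$-particle kernel is $n(n-1)$, which gives (12). ∎

**Proof of Theorem 2.** Put $c=\mu_0/2$. Apply (12) with $\omega=c/N$ and $\mu=(2N-1)\omega$. The minimum is attained at $n=N$. On the $N$-particle sector this says
$$H+\frac cN\mathcal L\ge\frac cN\,N(N-1),$$
which is (1).

Now let $0<\omega<c/N$. By (1), every sector with $L<N(N-1)$ has energy strictly above $\omega N(N-1)$. In the other sectors this value is attained only when $L=N(N-1)$ and $H=0$, that is, by the Laughlin function.

If $\omega\le c/(2N)$, then (1) gives $H+\omega(\mathcal L-N(N-1))\ge H/2$. On $(\ker H)^\perp$ this is at least $1/32$, by Theorem 1. ∎

## 5. The local density approximation

We now prove Theorem 3.

### The thermodynamic limit

The quantity $\mathcal P(D,\mu)$ is subadditive over disjoint sets. Magnetic translations show that it is translation invariant in $D$. It is convex in $\mu$, vanishes for $\mu\le0$, and lies between $0$ and $|D|(\mu+1)^2/4$ by (3).

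Put $p_s=\mathcal P(D_s,\cdot)/|D_s|$. Tiling a large square by copies of $D_s$ and a boundary strip shows that $\limsup_{s'\to\infty}p_{s'}\le p_s$. Hence $p_s\to p=\inf_sp_s$. By convexity the convergence is locally uniform.

Consider the gauge-invariant quasi-free state with mean occupation $\nu$ in each of the first $n$ orbitals. It has $h=2\rho^2$ by Wick's rule, and $\rho\to\nu$ locally uniformly as $n\to\infty$. Taking $\nu=\mu/4$ gives
$$p(\mu)\ge\mu^2/8\qquad(\mu\ge0).\tag{13}$$

### Lower bound in (2)

Tile the plane with squares of side $s$, and replace $V(x/R)$ by its minimum on each square. The definition of $\mathcal P$ bounds the energy below by a Riemann sum for $-R^2\int p_s(-V)$. Let $R\to\infty$ and then $s\to\infty$.

### Upper bound in (2)

Keep those squares $D^j$ of the tiling whose centres $x_j$ have $\mu_j:=-V(x_j/R)>0$. Their union $D$ lies in a disc $\{|x|\le C_1R\}$ for large $R$, and the $\mu_j$ are bounded. Choose unit vectors $\Phi_j$ attaining $\mathcal P(D^j,\mu_j)$ to within $1$, with densities $\rho_j,h_j$. Let $d(x)$ be the distance from $x$ to the grid lines.

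*Little energy lies near the grid.* By (3), $h_j-\mu_j\rho_j\ge h_j/2-C$. Hence $\int_{D^j}h_j\le Cs^2$. Let $D^j_-$ be the concentric square of side $s-2\sqrt s$. Then
$$\int_{D^j\setminus D^j_-}(h_j-\mu_j\rho_j)\le1-\mathcal P(D^j,\mu_j)+\mathcal P(D^j_-,\mu_j)=o(s^2)$$
uniformly in $j$, because $p_s\to p$ locally uniformly. So $g=\sum_j1_{D^j}(h_j+1)$ satisfies
$$\int g\le CR^2,\qquad\int e^{-d^2/16}g\le\delta_sR^2,\tag{14}$$
where $\delta_s\to0$ as $s\to\infty$.

*Pasting.* Consider $\Phi=\bigotimes_j\Phi_j$ in the Fock space over a direct sum of copies of the lowest Landau level. Let $\tilde a_x$ be the field of the $j$-th copy when $x\in D^j$, and zero when $x\notin D$. Put $\tilde u(x)=\tilde a_x\Phi$ and $\tilde F(x,y)=\tilde a_x\tilde a_y\Phi$. The proofs of (3) and (4) give
$$\|\tilde u(x)\|^2\le g(x),\qquad\|\tilde F(x,y)\|^2\le g(x)+g(y).$$
Localize $\Phi$ with the contraction $(u_j)_j\mapsto\Pi\sum_j1_{D^j}u_j$. This produces a state on the physical Fock space with
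$$\rho(x)=\|\Pi\tilde u(x)\|^2,\qquad h(x)=\|\Pi^{\otimes2}\tilde F(x,x)\|^2.$$

The disc $B=B(x,d(x))$ lies in a single square. The mean value property gives
$$\int_Bk(x,y)\tilde u(y)\,dy=(1-e^{-d(x)^2})\,\tilde u(x),$$
$$\iint_{B\times B}k(x,y)k(x,y')\tilde F(y,y')\,dy\,dy'=(1-e^{-d(x)^2})^2\,\tilde F(x,x).$$
On the complementary regions we use the Gaussian decay of $k$ and Cauchy–Schwarz. It follows that
$$\|\Pi\tilde u(x)-\tilde u(x)\|^2+\|\Pi^{\otimes2}\tilde F(x,x)-\tilde F(x,x)\|^2\le Ce^{-d(x)^2/4}\Big(g(x)+\int e^{-|x-y|^2/4}g(y)\,dy\Big).$$
Since $d(y)^2\le2d(x)^2+2|x-y|^2$, the integral of the right side is at most $C\delta_sR^2$, by (14).

On $\{|x|\le2C_1R\}$ the potential $V(x/R)$ is bounded. Outside this disc $\rho(x)\le CR^2e^{-|x|^2/8}$, so the potential energy there is negligible. For fixed $s$ and $R\to\infty$, we conclude that
$$\int\big(h+V(x/R)\rho\big)\le\sum_j\int_{D^j}(h_j-\mu_j\rho_j)+C\sqrt{\delta_s}\,R^2+o(R^2).$$
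The sum is at most $\sum_j\big(1-|D^j|\,p(\mu_j)\big)$. Divide by $R^2$, let $R\to\infty$, and then let $s\to\infty$. This proves (2).

### The plateau

Take $V=|x|^2-\mu$ and $R=\omega^{-1/2}$ in (2). The corresponding operator is $G_{\omega,\mu-\omega}$. Since $E_0$ is monotone in $\mu$ and $J$ is continuous,
$$\lim_{\omega\to0}\omega E_0(\omega,\mu)=-J(\mu).\tag{15}$$
Comparison with (12) gives $J(\mu)=\mu^2/4$, and so $p(\mu)=\mu/2$, on $[0,\mu_0]$. Convexity and (13) now give the assertion about $\mu_c$, with $\mu_0\le\mu_c\le4$. ∎

## 6. The yrast curve

We now prove Theorem 4.

### Shape of $Y$

By (13), $Y$ is finite on $(0,\infty)$. It is a supremum of convex functions, so it is convex and continuous. Since $J(\mu)\ge\mu^2/4$, it vanishes for $\ell\ge1$.

Let $\ell_*(\mu)=J(\mu)/p(\mu)^2$. This equals $1$ on $(0,\mu_c]$, and $\ell_*(\mu)\le\mu/p(\mu)\to0$ as $\mu\to\infty$. For almost every $\mu>\mu_c$, convexity of $p$ gives
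$$p(\mu)^2=2\int_0^\mu pp'<2p'(\mu)J(\mu).$$
Hence $\ell_*'=(p^2-2Jp')/p^3<0$. So $\ell_*$ is a decreasing homeomorphism from $[\mu_c,\infty)$ onto $(0,1]$.

The $\mu$-derivative of $\mu-2\sqrt{\ell J(\mu)}$ is $1-\sqrt{\ell/\ell_*(\mu)}$. For $\ell<1$ the supremum is therefore attained exactly where $\ell_*(\mu)=\ell$. At that point
$$Y(\ell)=\mu-\frac{2J(\mu)}{p(\mu)},\tag{16}$$
and $-\sqrt{J(\mu)/\ell}=-p(\mu)$ is a subgradient of $Y$. This subgradient is continuous and strictly increasing in $\ell$, and it tends to $-\mu_c/2$ as $\ell\uparrow1$. This proves the stated properties of $Y$. Formula (16) also holds for $\ell=1$ and $0<\mu\le\mu_c$.

### Lower bound

We have $I_N(L)\ge E_0(\omega,\mu)+\mu N-\omega L$. Take $\omega=N^{-1}\sqrt{J(\mu)/\ell}$ and use (15). Optimizing over $\mu$ gives $\liminf I_N(L)/N\ge Y(\ell)$.

### Upper bound

We need two monotonicity properties. First, $I_N(L)$ is nonincreasing in $L$, because multiplication by $\sum z_i$ commutes with $H$.

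Second, it is nondecreasing in $N$. Indeed, let $\Psi$ be a normalized minimizer for $I_{N+1}(L)$. Each $a_x\Psi$ has degree at most $L$, and
$$\int\|a_x\Psi\|^2dx=N+1,\qquad\int\langle a_x\Psi,Ha_x\Psi\rangle\,dx=(N-1)I_{N+1}(L).$$

Now take a joint eigenvector in the ground space of $G_{\omega,\mu}$, with particle number $n_\omega$ and angular momentum $L_\omega$. For $t,\mu'>0$,
$$E_0(t\omega,\mu')\le E_0(\omega,\mu)+(t-1)\omega L_\omega-(\mu'-\mu)n_\omega .$$
By (15), $\omega E_0(t\omega,\mu')\to-J(\mu')/t$, which is differentiable in $(t,\mu')$. Varying each parameter in both directions shows that, as $\omega\to0$,
$$\omega n_\omega\to p(\mu),\qquad\omega^2L_\omega\to J(\mu),\qquad\omega I_{n_\omega}(L_\omega)\to\mu p(\mu)-2J(\mu).$$

Fix $0<\ell'<\min(\ell,1)$ and $\delta>0$ with $(1+\delta)^2\ell'<\ell$. Choose $\mu$ with $\ell_*(\mu)=\ell'$, and set $\omega=p(\mu)/((1+\delta)N)$. For large $N$ we have $n_\omega\ge N$ and $L_\omega\le L$. By monotonicity and (16),
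$$\limsup I_N(L)/N\le(1+\delta)Y(\ell').$$
Letting $\delta\to0$ and $\ell'\to\min(\ell,1)$ proves (a).

### Density

Let $N\omega\to p(\mu)$, $R=\omega^{-1/2}$ and $V=|x|^2-\mu$. Test $H+\omega\mathcal L$ in a sector with $L/N^2\to\ell_*(\mu)$. By (a) and (16), every $N$-particle ground state satisfies
$$R^{-2}\int\big(h+V(x/R)\rho\big)\le-J(\mu)+o(1)=-\int p(-V)+o(1).$$
For real $\varphi\in C_c(\mathbb C)$ and $t\in\mathbb R$, apply (2) to $V+t\varphi$ and subtract. This gives
$$\liminf\ t\int\varphi(x)\rho(Rx)\,dx\ \ge\ \int\big(p(-V)-p(-V-t\varphi)\big)\,dx .$$
The convex function $p$ is differentiable outside a countable set, hence at $-V(x)$ for almost every $x$. Divide by $t$ and let $t\to0^\pm$. Dominated convergence proves (b). ∎
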